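\documentclass{article}
\usepackage[USenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=$(\roman*)$}

\newcommand{\NS}{\mathrm{NS}_{\omega_1}}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\AD}{\mathrm{AD}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\Anc}{\mathrm{Anc}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\lh}{\mathrm{lh}}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\forces}{\Vdash}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\diacol}{\diamondsuit(\omega_1^{<\omega})}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
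\newtheorem{fact}[thm]{Fact}
\newtheorem{thmh}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\newtheorem{queh}[thmh]{Question}

\title{Forcing ``$\NS$ is $\omega_1$-dense'' From a Weakly Compact Woodin Cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that ``$\NS$ is $\omega_1$-dense'' can be forced by stationary set preserving forcing from a weakly compact Woodin cardinal, and by semiproper forcing from a Woodin cardinal of Mitchell order at least $3$. We also force Lietz's axiom $\QM$ by semiproper forcing from a single supercompact cardinal. The previous constructions needed a limit of supercompact cardinals, at least in a rank initial segment of the universe. In the other direction, we show that over a universe with a proper class of Woodin cardinals and uncountably many suitably definable reals, any $\omega_1$-preserving forcing of a dense ideal leads to divergent models of $\AD^+$.
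\end{abstract}

\section{Introduction}

\subsection{History of the problem}
An ideal $I$ on $\omega_1$ is $\omega_1$-dense if $(\mathcal P(\omega_1)/I)^+$ has a dense subset of size $\omega_1$. The notion grew out of a problem of Ulam, and we refer to \cite{lietz} for that story. Woodin forced a normal $\omega_1$-dense ideal from an almost huge cardinal, and later found the exact consistency strength.

\begin{thmh}[Woodin, \cite{woodin}]
Over $\ZFC$, ``$\NS$ is $\omega_1$-dense'' is equiconsistent with the existence of infinitely many Woodin cardinals.
\end{thmh}

His model is a forcing extension of a model of determinacy. Forcing over an arbitrary model of $\ZFC$ with large cardinals, while keeping $\omega_1$, is a different task. For the weaker statement ``$\NS$ is saturated'', Foreman-Magidor-Shelah \cite{fms} did it from a supercompact cardinal, and Shelah \cite{shelah} reduced the assumption to a Woodin cardinal. Both forcings are semiproper.

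\begin{queh}[Woodin, {\cite[Chapter 11]{woodin}}]
Does some large cardinal assumption yield a semiproper forcing that makes $\NS$ $\omega_1$-dense?
\end{queh}

Lietz gave a positive answer. He also isolated a forcing axiom $\QM$, see Definition \ref{qmdefn}, which implies that $\NS$ is $\omega_1$-dense, as well as $\mathrm{SRP}$ and $\mathbb Q_{\max}$-$(\ast)$.

\begin{thmh}[Lietz, \cite{lietz}]\label{lietzthm}\
\begin{enumerate}
\item If $\kappa$ is an inaccessible limit of ${<}\kappa$-supercompact cardinals, then a stationary set preserving forcing makes $\NS$ $\omega_1$-dense. With a supercompact cardinal below $\kappa$, a semiproper forcing does.
\item If there is a supercompact limit of supercompact cardinals, then a semiproper forcing forces $\QM$.
\end{enumerate}
\end{thmh}

To our knowledge these bounds have not been improved. There is recent progress on dense ideals, notably \cite{astwz} and \cite{ms}, but there the forcing takes place over choiceless models. We take the step that corresponds to Shelah's, from supercompact cardinals to the region of Woodin cardinals.

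\begin{thmh}\label{main}\
\begin{enumerate}
\item If there is a weakly compact Woodin cardinal, then there is a stationary set preserving forcing $\PP$ with $V^\PP\models$ ``$\NS$ is $\omega_1$-dense''.
\item If there is a Woodin cardinal of Mitchell order at least $3$, then there is a semiproper such forcing.
\end{enumerate}
\end{thmh}

For $(i)$ it is enough to have an inaccessible $\kappa$ such that, for stationarily many inaccessible $\gamma<\kappa$, the Woodin cardinals are stationary in $\gamma$. The assumption of $(ii)$ is satisfied by any Shelah cardinal, and by each single one of the ${<}\kappa$-supercompact cardinals of Theorem \ref{lietzthm}. For $\QM$ we reach the best known bound for Martin's Maximum.

\begin{thmh}\label{mainqm}
If there is a supercompact cardinal, then there is a semiproper forcing $\PP$ with $V^\PP\models\QM$.
\end{thmh}

One might hope to lower the assumption of Theorem \ref{main} to infinitely many Woodin cardinals. There is an obstruction. Let $\mathcal O$ be the set of reals that are ordinal definable in $L(A,\RR)$ for some universally Baire $A\subseteq\RR$.

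\begin{thmh}\label{lower}
Suppose there is a proper class of Woodin cardinals and $\mathcal O$ is uncountable. If an $\omega_1$-preserving forcing adds a normal $\omega_1$-dense ideal on $\omega_1$, then some forcing extension has divergent models of $\AD^+$, and hence an inner model of $\AD_{\RR}+$``$\Theta$ is regular''.
\end{thmh}

We do not determine the optimal assumption. In particular we leave open whether a Woodin limit of Woodin cardinals suffices.

\subsection{The method}
From \cite{lietz} we take the plan of preserving a witness $f$ of Woodin's principle $\diacol$, and of protecting a stationary set by making it contain one of the sets $S_b$ derived from $f$. We use neither the iteration theorem of \cite{lietzit} nor the Asper\'o-Schindler forcing, which are the two main tools there.

Section \ref{anchorsection} introduces a simple forcing that protects many stationary sets at once. In Section \ref{codesection} we replace iterations by a forcing $\PP_\gamma$ whose conditions are small forcings. It is a relative of Viale's category forcings \cite{viale}. The heart of the paper is Section \ref{limitsection}, where one Woodin cardinal is used to take limits of $\omega$-sequences of such conditions. The limit is a tree forcing in the style of Namba, and we analyze it by combining the usual closed game argument for Namba forcing \cite[Chapter XI]{shelah} with the end extension argument for the stationary tower \cite{larson}. Theorems \ref{main} and \ref{mainqm} are derived in Section \ref{finalsection}, and Theorem \ref{lower} in Section \ref{lowersection}.

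\section{Notation}

The letter $\theta$ stands for a sufficiently large regular cardinal, and $X\prec H_\theta$ is always countable. For countable $x,y$ we put $\delta^x=x\cap\omega_1$, and $x\sqsubseteq y$ means that $x\subseteq y$ and $\delta^x=\delta^y$. Stationarity in $[Z]^\omega$ has its usual meaning. We freely lift and project stationary sets, and we use that $e\subseteq[Z]^\omega$ is stationary whenever $e,Z\in X\prec H_\theta$ and $X\cap Z\in e$.

If $Z\in X\prec H_\theta$ and $a\in Z$, then
$$X(a)=\{F(a)\mid F\in X\text{ is a function on }Z\}$$
is an elementary substructure of $H_\theta$ that includes $X\cup\{a\}$. If $U\in X$ is a normal measure on $\gamma$ and $\xi\in\bigcap(U\cap X)$, then
\begin{equation}\label{endext}
X(\xi)\cap V_\beta=X\cap V_\beta\quad\text{for all }\beta\in X\cap\gamma.
\end{equation}

A cardinal $\mu<\gamma$ is ${<}\gamma$-$\cA$-strong if for each $\lambda<\gamma$ there is $j\colon V\to M$ with critical point $\mu$, $j(\mu)>\lambda$, $V_\lambda\subseteq M$ and $j(\cA)\cap V_\lambda=\cA\cap V_\lambda$. An inaccessible $\gamma$ is Woodin if there is such a $\mu$ for every $\cA\subseteq V_\gamma$. This is a $\Pi^1_1$-property of $V_\gamma$. Forcings of size ${<}\gamma$ preserve it, and they lift normal measures on $\gamma$.

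We identify a forcing with the nonzero part of its Boolean completion. $B\res q$ is the part of $B$ below $q$.

\section{$\diacol$ and Anchors}\label{anchorsection}

\subsection{Slim sets}
Let $\CC=\omega_1^{<\omega}$, ordered by end extension. Fix a function $f$ on $\omega_1$ with $f(\alpha)\in\alpha^{\leq\omega}$. We say that $f(\alpha)$ \emph{meets} $D\subseteq\CC$ if it has an initial segment in $D$. All elementary substructures are assumed to contain $f$. The next definition is from \cite{lietz}, with filters on $\CC$ replaced by their unions.

\begin{defn}\
\begin{enumerate}
\item $S_b=\{\alpha<\omega_1\mid b\subseteq f(\alpha)\}$ for $b\in\CC$.
\item A countable set $x$ is \emph{slim} if $\delta^x$ is an ordinal and $f(\delta^x)$ meets every dense subset of $\CC$ that belongs to $x$.
\item $f$ \emph{witnesses} $\diacol$ if for all $b\in\CC$ there are stationarily many slim $X\prec H_\theta$ with $b\subseteq f(\delta^X)$.
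\item A forcing \emph{preserves} $f$ if it forces that $f$ witnesses $\diacol$. This includes the preservation of $\omega_1$.
\item For $B\in X\prec H_\theta$, a condition $q\in B$ is \emph{$(X,f)$-semigeneric} if it forces that $f(\delta^X)$ meets $\dot D$ for every name $\dot D\in X$ for a dense subset of $\CC$.
\end{enumerate}
\end{defn}

The set of $c\in\CC$ with a given entry $\xi$ is dense. Hence an $(X,f)$-semigeneric condition forces that $X\sqsubseteq X[\dot G]$ and that $X[\dot G]$ is slim.

\begin{defn}[Lietz]\label{qmdefn}
$\QM$ asserts that there is a witness $f$ of $\diacol$ such that, for every forcing that preserves $f$, any $\omega_1$ many dense sets are met by a filter.
\end{defn}

By \cite[Section 3]{lietz}, $f$ is a witness iff for each $b$ and each sequence $\langle D_i\mid i<\omega_1\rangle$ of dense subsets of $\CC$ there are stationarily many $\alpha\in S_b$ such that $f(\alpha)$ meets $D_i$ for all $i<\alpha$. The dense sets $\{c\mid\max c>\xi\}$ can be used to force $\alpha$ into a given club, and to rule out that $\omega_1$ gets countable cofinality. So we have the following criterion.

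\begin{fact}\label{criterion}
$B$ preserves $f$ iff for all $p\in B$, $b\in\CC$ and names $\langle\dot D_i\mid i<\omega_1\rangle$ for dense subsets of $\CC$, there are $\alpha\in S_b$ and $q\leq p$ such that $q$ forces $f(\alpha)$ to meet $\dot D_i$ for all $i<\alpha$.
\end{fact}

From now on $f$ witnesses $\diacol$. The letter $\nu$ denotes an ordinal above $\omega_1$, so that $V_\nu$ contains all subsets of $\CC$.

\subsection{The anchoring forcing}

\begin{defn}
Let $Z=V_\nu$ and let $e\subseteq[Z]^\omega$ consist of slim sets.
\begin{enumerate}
\item $c\in\CC$ is a \emph{root} of $e$ if $e_{c'}=\{x\in e\mid c'\subseteq f(\delta^x)\}$ is stationary for all $c'\supseteq c$.
\item In an outer model with the same $\omega_1$, $e$ is \emph{anchored at} $c$ if there are a continuous increasing sequence $\langle x_\alpha\mid\alpha<\omega_1\rangle$ of countable sets with union $Z$ and a club $C$ such that $x_\alpha\in e$ for all $\alpha\in C\cap S_c$.
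\end{enumerate}
\end{defn}

Being anchored at $c$ passes to extensions of $c$ and to larger models with the same $\omega_1$. If $e$ is anchored at $c$ in a model where $f$ is a witness, then that model has slim $Y\prec H_\theta$, containing any given parameter, with $c\subseteq f(\delta^Y)$ and $Y\cap Z\in e$.

\begin{lemm}\label{root}
Every stationary set $e\subseteq[V_\nu]^\omega$ of slim sets has a root.
\end{lemm}
\begin{proof}
Otherwise $D=\{c\mid e_c\text{ is nonstationary}\}$ is dense. Take $X\prec H_\theta$ with $e,\nu,D\in X$ and $X\cap V_\nu\in e$. Some $c\in D$ is an initial segment of $f(\delta^X)$. Then $e_c\in X$ and $X\cap V_\nu\in e_c$, a contradiction.
\end{proof}

\begin{defn}
For $L<\omega$, conditions in $\Anc(\nu,L)$ are pairs $p=(h^p,z^p)$ as follows.
\begin{enumerate}
\item $h^p$ is a countable partial function on $\omega_1^{L+1}$. Each value $h^p(c)$ is a set of slim subsets of $V_\nu$ that has $c$ as a root.
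\item $z^p$ is a continuous increasing sequence of countable subsets of $V_\nu$ whose length is $0$ or a countable successor ordinal.
\item For each entry $x$ of $z^p$ there is $c\in\dom(h^p)$ with $c\subseteq f(\delta^x)$ and $x\in h^p(c)$.
\end{enumerate}
The order is extension of $h^p$ and end extension of $z^p$.
\end{defn}

The set of all slim subsets of $V_\nu$ is a legal value at every $c$. We call it the trivial value. For $T\subseteq\omega_1$, let $e_T$ be the set of slim $x\subseteq V_\nu$ with $\delta^x\in T$.

\begin{lemm}\label{anchor}
Let $Q=\Anc(\nu,L)$.
\begin{enumerate}
\item Suppose $X\prec H_\theta$ is slim, $Q\in X$, $p\in Q\cap X$ and $c=f(\delta^X)\res(L+1)$. If $c\notin\dom(h^p)$ or $X\cap V_\nu\in h^p(c)$, then there is an $(X,f)$-semigeneric $q\leq p$.
\item $Q$ preserves $f$.
\item If $\nu_0\leq\nu$ and $e\subseteq[V_{\nu_0}]^\omega$ has a root of length ${\leq}L$, then $Q$ forces that $e$ is anchored at some $c$.
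\item If $e_T$ is nonstationary, then $Q$ forces that $T$ is nonstationary.
\end{enumerate}
\end{lemm}
\begin{proof}
Any condition can be extended so that the last entry of $z^p$ contains a given $v\in V_\nu$. Indeed, choose $c'\notin\dom(h^p)$, give it the trivial value, and append a large enough slim $x$ with $c'\subseteq f(\delta^x)$.

$(i)$ Adding $c$ with the trivial value if necessary, assume $X\cap V_\nu\in h^p(c)$. If $p'\in Q\cap X$ and $\dot D\in X$ names a dense set, then
$$\{d\in\CC\mid\exists p''\leq p'\ p''\forces d\in\dot D\}$$
is dense and in $X$. So some $p''\leq p'$ in $X$ forces that $f(\delta^X)$ meets $\dot D$. Build a descending sequence $\langle p_n\mid n<\omega\rangle$ in $X$ below $p$ that handles all such $\dot D$ and puts every $v\in X\cap V_\nu$ into some entry. Take the coordinatewise union and append $X\cap V_\nu$. The result is the desired $q$.

$(ii)$ Let $p,b$ and names as in Fact \ref{criterion} be given. We may assume $\lh(b)>L$. Put $c=b\res(L+1)$. There is a slim $X$ containing all these objects with $b\subseteq f(\delta^X)$. If $c\in\dom(h^p)$ we can also have $X\cap V_\nu\in h^p(c)$, because $c$ is a root of $h^p(c)$. Now apply $(i)$.

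$(iii)$ Lifting $e$ does not change its roots, so assume $\nu_0=\nu$. Then $e$ has $\omega_1$ many roots of length $L+1$. By density, the generic function takes the value $e$ at one of them, say $c$. The generic sequence $\langle x_\alpha\mid\alpha<\omega_1\rangle$ has union $V_\nu$, and $\delta^{x_\alpha}=\alpha$ on a club. It anchors $e$ at $c$.

$(iv)$ Let $F\colon V_\nu^{<\omega}\to V_\nu$ be such that no member of $e_T$ is closed under $F$. For club many $\alpha$, the slim set $x_\alpha$ is closed under $F$ and $\delta^{x_\alpha}=\alpha$. No such $\alpha$ is in $T$.
\end{proof}

\subsection{Faithful forcings}
To obtain semiproper forcings, we add $f$ generically and keep track of the ground model. Work in a model $V_0$. Let $\FF$ consist of the functions $p$ on a countable ordinal with $p(\alpha)\in\alpha^{\leq\omega}$, ordered by extension. Let $f$ be the generic function and $V=V_0[f]$.

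\begin{defn}
Suppose $a\in V_0$ is stationary in $V_0$ and consists of countable elementary substructures of $H_\theta^{V_0}$. For $\eta<\omega_1$, let
$$e(a,\eta)=\{X_0[f]\mid X_0\in a,\ X_0\sqsubseteq X_0[f]\text{ and }f(\delta^{X_0})(0)>\eta\}.$$
A forcing $B\in V$ is \emph{faithful} if for all $p\in B$ and all such $a,\eta$ there are $X\in e(a,\eta)$ and an $(X,f)$-semigeneric $q\leq p$.
\end{defn}

By shrinking $a$ we may demand that $X$ contains any given parameter. Semigenericity depends only on the nice names in $X$ for subsets of $\CC$. So, by lifting and projecting $a$, the definition does not depend on $\theta$ once $H_\theta$ contains the set of these names.

\begin{lemm}\label{faithful}\
\begin{enumerate}
\item For all $a$ as above and $b\in\CC$ there is $X_0\in a$ such that $X_0\sqsubseteq X_0[f]$, $X_0[f]$ is slim and $b\subseteq f(\delta^{X_0})$. In particular, $f$ witnesses $\diacol$ and the trivial forcing is faithful.
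\item If $B$ is faithful and preserves $f$, then the same holds for $B\ast\Anc(\nu,L)$.
\item If $\FF$ forces that $\dot B$ is faithful, then $\FF\ast\dot B$ is semiproper in $V_0$.
\end{enumerate}
\end{lemm}
\begin{proof}
$(i)$ Given $p\in\FF$, take $X_0\in a$ containing $p$ and $b$. Take a filter on $(\FF\times\CC)\cap X_0$ that is generic over $X_0$ and contains $(p,b)$. Its two coordinates give a function $p'$ on $\delta=\delta^{X_0}$ and some $g\in\delta^\omega$. The condition $p'\cup\{(\delta,g)\}$ forces that $X_0$ is as required.

$(ii)$ Let $(p,\dot r)$, $a$ and $\eta$ be given. Strengthening $p$ and increasing $\eta$, we may assume $p$ forces that $c(0)\leq\eta$ for all $c\in\dom(h^{\dot r})$. Take $X\in e(a,\eta)$ containing the relevant objects, and an $(X,f)$-semigeneric $q\leq p$. Then $q$ forces that Lemma \ref{anchor}$(i)$ applies to $X[\dot G]$ and $\dot r$.

$(iii)$ This is Shelah's argument relating semiproperness to semistationary sets. If the claim fails, pressing down yields one condition $(p_0,\dot p)$ and a stationary set $a$ of models $X_0$ for which $(p_0,\dot p)$ has no semigeneric extension. Let $f$ extend $p_0$. By faithfulness there are $X_0\in a$ and a $B$-generic $H\ni\dot p^f$ with $X_0\sqsubseteq X_0[f][H]$. Some condition below $(p_0,\dot p)$ forces this, a contradiction.
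\end{proof}

\begin{conv}
We treat two settings in parallel.
\begin{enumerate}[label=(\alph*)]
\item $\Gamma$ is the class of forcings that preserve $f$.
\item $V=V_0[f]$ as above, and $\Gamma$ is the class of faithful forcings that preserve $f$.
\end{enumerate}
In both, $\Gamma$ contains the trivial forcing and is closed under isomorphism, under $B\mapsto B\res q$ and under $B\mapsto B\ast\Anc(\nu,L)$.
\end{conv}

\section{A Forcing Made of Forcings}\label{codesection}

\begin{defn}
A \emph{code} is a triple $p=(B_p,\alpha_p,\dot A_p)$ such that
\begin{enumerate}
\item $B_p\in\Gamma$ is the nonzero part of a complete Boolean algebra, and its elements are ordinals below $\alpha_p$, and
\item $\dot A_p$ is a $B_p$-name for a subset of $\alpha_p$ with $\forces\dot A_p\cap B_p=\dot G$.
\end{enumerate}
A set of ordinals $A$ in an outer model \emph{realizes} $p$ if $H=A\cap B_p$ is $B_p$-generic over $V$ and $A\cap\alpha_p=\dot A_p^H$. We let $p'\leq p$ if $\alpha_p\leq\alpha_{p'}$ and $B_{p'}$ forces that $\dot A_{p'}$ realizes $p$. For inaccessible $\gamma$, $\PP_\gamma$ is the set of codes in $V_\gamma$ with this order.
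\end{defn}

A set that realizes $p'\leq p$ also realizes $p$, so $\leq$ is a preorder. For $q\in B_p$, let $p\res q\leq p$ be the code obtained by replacing $B_p$ with $B_p\res q$. A set $A$ realizes $p\res q$ iff it realizes $p$ and $q\in A$.

If $p'\leq p$, then any $B_{p'}$-generic filter $H'$ \emph{induces} the $B_p$-generic filter $\dot A_{p'}^{H'}\cap B_p$. For $r\in B_{p'}$ put $\pi(r)=\bigwedge\{q\in B_p\mid r\forces q\in\dot A_{p'}\}$. For $B_p$-generic $H$ put $B_{p'}/H=\{r\mid\pi(r)\in H\}$. As usual, if this quotient is nonempty, then its generic filters over $V[H]$ are exactly the $B_{p'}$-generic filters that induce $H$.

\begin{lemm}\label{codes}
Let $\gamma$ be inaccessible.
\begin{enumerate}
\item Suppose $p\in\PP_\gamma$, $B\in\Gamma\cap V_\gamma$, $\alpha_p\leq\alpha<\gamma$ and $\dot A$ is a $B$-name for a subset of $\alpha$ that realizes $p$. Then there is $p'\leq p$ in $\PP_\gamma$ with $\alpha_{p'}>\alpha$, $B_{p'}\cong B$ and $\dot A_{p'}\cap\alpha=\dot A$ under this isomorphism.
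\item Let $F\subseteq\PP_\gamma$ be a directed set in an outer model. Suppose that for each $p\in F$ and each dense $D\subseteq B_p$ in $V$ there are $q\in D$ and $p'\in F$ with $p'\leq p\res q$. Then there is a canonical $A_F\subseteq\gamma$ that realizes all $p\in F$.
\item If $G$ is $\PP_\gamma$-generic, then $G=\{p\in\PP_\gamma\mid A_G\text{ realizes }p\}$.
\end{enumerate}
\end{lemm}
\begin{proof}
$(i)$ Copy $B$ to a set of ordinals above $\alpha$ and let $\dot A_{p'}$ name $\dot A\cup\dot G$.

$(ii)$ For $p\in F$ let $H_p=\{q\in B_p\mid\exists p'\in F\ p'\leq p\res q\}$. This set is upwards closed, its members are pairwise compatible, and it meets every dense set in $V$. So it is a generic filter. Let $p'\leq p$ be in $F$. If $q$ is in the filter induced by $H_{p'}$, then $p'\res r\leq p\res q$ for some $r\in H_{p'}$, so $q\in H_p$. Hence $H_{p'}$ induces $H_p$. The sets $\dot A_p^{H_p}$ therefore cohere, and we let $A_F$ be their union.

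$(iii)$ If $p'\leq p$ and $D\subseteq B_p$ is dense, then $p'\res r\leq p\res q$ for some $r\in B_{p'}$ and $q\in D$. So $(ii)$ applies to $G$. Conversely, suppose $A_G$ realizes $p$. By $(i)$ there is $p'\in G$ with $\alpha_{p'}\geq\alpha_p$. Some $r\in H_{p'}$ forces that $\dot A_{p'}$ realizes $p$. Then $p'\res r\in G$ and $p'\res r\leq p$.
\end{proof}

\begin{defn}
A \emph{request} is a pair $(\nu,L)$ with $\omega_1<\nu<\gamma$ and $L<\omega$. We say that $p'$ \emph{answers} $(\nu,L)$ over $p$ if $p'\leq p$, $\alpha_{p'}>\nu$ and $B_{p'}$ forces the following, where $H$ is the induced $B_p$-generic filter. Whenever $\nu_0\leq\nu$ and $e\in V[H]$ is, in $V[H]$, a set of slim subsets of $V_{\nu_0}$ with a root of length ${\leq}L$, then $e$ is anchored at some $c$.
\end{defn}

An answer to a request also answers all coordinatewise smaller requests. By Lemmas \ref{anchor} and \ref{codes}$(i)$, for all $p\in\PP_\gamma$ and $q\in B_p$, every request has an answer $p'\leq p\res q$ over $p$ in $\PP_\gamma$.

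\section{Limits at a Woodin Cardinal}\label{limitsection}

Throughout this section $\gamma$ is a Woodin cardinal.

\subsection{End extensions}

\begin{lemm}\label{catch}
Let $\cA\subseteq V_\gamma$ be a set of triples $(Q,q,c)$, where $Q$ preserves $f$, $q\in Q$ and $c\in\CC$. Assume that for each $\nu<\gamma$ and each stationary set $e$ of slim subsets of $V_\nu$ there is $(Q,q,c)\in\cA$ such that $q$ forces ``$e$ is anchored at $c$''.

Then for every slim $X\prec H_\theta$ with $\gamma,\cA\in X$ there is $a=(Q,q,c)\in\cA$ such that $c\subseteq f(\delta^X)$, $X\sqsubseteq X(a)$ and some $q'\leq q$ is $(X(a),f)$-semigeneric.
\end{lemm}
\begin{proof}
Let $\mu\in X$ be ${<}\gamma$-$\cA$-strong. For countable $x\subseteq V_{\mu+1}$ and $a\in V_\mu$ put
$$x(a)=\{F(a)\mid F\in x,\ F\colon V_\mu\to V_\mu\}.$$
Call a slim $x\subseteq V_{\mu+1}$ \emph{good} if there are $a=(Q,q,c)\in\cA\cap V_\mu$ and $q'\leq q$ such that $c\subseteq f(\delta^x)$ and $q'$ forces $f(\delta^x)$ to meet $\dot D$ for every $Q$-name $\dot D\in x(a)$ for a dense subset of $\CC$.

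For $x=X\cap V_{\mu+1}$ we have $x(a)=X(a)\cap V_\mu$, and $V_\mu$ contains all nice $Q$-names for subsets of $\CC$. So we are done if this $x$ is good. Otherwise, the set $e$ of slim subsets of $V_{\mu+1}$ that are not good is stationary.

Choose $a=(Q,q,c)\in\cA$ such that $q$ forces that $e$ is anchored at $c$. Choose $\lambda<\gamma$ with $a\in V_\lambda$ and let $j\colon V\to M$ witness the strength of $\mu$ for $\lambda$. Thus $a\in j(\cA\cap V_\mu)$. Let $K\ni q$ be $Q$-generic over $V$. In $V[K]$ take a slim elementary substructure $Y$ of some large $H_{\theta'}$ such that
\begin{itemize}
\item $a$, $K$ and $j\res V^V_{\mu+1}$ belong to $Y$,
\item $c\subseteq f(\delta^Y)$ and
\item $x=Y\cap V^V_{\mu+1}\in e$.
\end{itemize}
As $x$ is countable in $V$, we have $j(x)=j[x]\subseteq Y$. Hence $j(x)(a)\subseteq Y$. Also $j(f)=f$ and $\delta^{j(x)}=\delta^Y$. Since $Y$ is slim and contains $K$, the sequence $f(\delta^{j(x)})$ meets $\dot D^K$ for every name $\dot D\in j(x)(a)$ for a dense set. This is a statement about $M[K]$, so some $q'\leq q$ forces it over $M$. Thus $j(x)$ is good in $M$, and so $x$ is good. This contradicts $x\in e$.
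\end{proof}

\subsection{The tree forcing}

A \emph{stem} is a nonempty finite descending sequence $s$ in $\PP_\gamma$. We write $p_s$ for its last entry and $B_s$ for $B_{p_s}$. A \emph{node} is a pair $u=(s,q)$ with $q\in B_s$, and we put $[u]=p_s\res q$. Nodes are ordered by
$$u'=(s',q')\leq u=(s,q)\iff s\subseteq s'\text{ and }[u']\leq[u].$$
If $s'=s$, we call $u'\leq u$ a \emph{strengthening} of $u$. We say that $u'\leq u$ \emph{answers} a request over $u$ if $s'$ properly extends $s$ and the first new entry $s'(\lh(s))$ answers the request over $p_s$.

\begin{defn}
A \emph{tree} is a nonempty set $\cT$ of nodes such that for all $u\in\cT$
\begin{enumerate}
\item all strengthenings of $u$ are in $\cT$ and
\item every request is answered over $u$ by some node in $\cT$.
\end{enumerate}
$\NN_\gamma$ is the set of trees, ordered by inclusion.
\end{defn}

The set $\cU$ of all nodes is a tree. If $u\in\cT$, then so is the \emph{restriction} $\cT\res u=\{u'\in\cT\mid u'\leq u\}$.

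\begin{lemm}\label{branch}
If $G$ is $\NN_\gamma$-generic, then in $V[G]$ there is a canonical $A\subseteq\gamma$ that realizes $[u]$ whenever $\cU\res u\in G$.
\end{lemm}
\begin{proof}
We apply Lemma \ref{codes}$(ii)$ to $F=\{[u]\mid\cU\res u\in G\}$. Every tree has a restriction to one of its nodes. So each $\cT\in G$ has a node $u$ with $\cU\res u\in G$, and it follows that $F$ is directed. Suppose $\cT\subseteq\cU\res u$ and $D\subseteq B_{[u]}$ is dense. Any node of $\cT$ has a strengthening $u'$ with $[u']\leq[u]\res q$ for some $q\in D$, and $\cT\res u'$ forces $[u']\in F$.
\end{proof}

Fix a family $\cR\subseteq\NN_\gamma$ that is closed under restrictions. For $E\subseteq\cR\times\CC$, we say that a tree $\cT^*$ \emph{catches $E$ at $\alpha$} if
$$\{\cT\mid\exists c\subseteq f(\alpha)\ (\cT,c)\in E\}$$
is predense below $\cT^*$ in $\NN_\gamma$. The main result of this section is the following.

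\begin{thm}\label{limit}
Let $\cT_0\in\cR$.
\begin{enumerate}
\item Let $\langle E^i\mid i<\omega_1\rangle$ be dense subsets of $\cR\times\CC$ and $b\in\CC$. Then there are $\alpha\in S_b$ and a tree $\cT^*\subseteq\cT_0$ that catches $E^i$ at $\alpha$ for all $i<\alpha$.
\item Suppose $\gamma$ is also measurable, $(s_0,q_0)\in\cT_0$, the model $X_*\prec H_\theta$ contains $\gamma,\PP_\gamma,\cR,\cT_0,s_0$, and $q_0$ is $(X_*,f)$-semigeneric. Then there is a tree $\cT^*\subseteq\cT_0$ that catches at $\delta^{X_*}$ every dense $E\subseteq\cR\times\CC$ in $X_*$.
\end{enumerate}
\end{thm}

\subsection{The game}

Fix $\alpha<\omega_1$ and a sequence $\vec E=\langle E_n\mid n<\omega\rangle$ of dense subsets of $\cR\times\CC$.

\begin{defn}
A \emph{position} is a triple $(n,u,\cT)$ with $n<\omega$ and $u\in\cT\in\cR$. Its strengthenings are obtained by strengthening $u$. A \emph{response} to a request at $(n,u,\cT)$ is a position $(n+1,u',\cT')$ such that
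\begin{enumerate}
\item $\cT'\subseteq\cT$,
\item $u'$ answers the request over $u$ and
\item $(\cT',c)\in E_n$ for some $c\subseteq f(\alpha)$.
\end{enumerate}
By recursion on $\xi$, a position is \emph{$\xi$-lost} if there is a request such that every response to it has a strengthening which is $\xi'$-lost for some $\xi'<\xi$. It is \emph{lost} if it is $\xi$-lost for some $\xi$, and \emph{safe} if none of its strengthenings is lost.
\end{defn}

At a position which is not lost, every request has a safe response.

\begin{lemm}\label{fusion}
If $(0,u_0,\cT_0)$ is safe, then some tree $\cT^*\subseteq\cT_0$ catches every $E_n$ at $\alpha$.
\end{lemm}
\begin{proof}
We build sets $J_n$ of safe positions, starting with $J_0=\{(0,u_0,\cT_0)\}$. Let $t\in J_n$. List in order type $\gamma$ all pairs of a strengthening of $t$ and a request, and choose a safe response for each pair. These responses are the children of $t$, and $J_{n+1}$ is the set of all children of members of $J_n$.

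We make the choices so that distinct children of $t$ have distinct first new entries in their stems. This is possible because at each step we may raise $\nu$ above $\alpha_p$ for all first new entries $p$ used before. As a result, if $t,t'\in\bigcup_nJ_n$ and the stem of $t'$ extends that of $t$, then $t'$ is $t$ or a descendant of $t$.

Let $\cT^*$ consist of all strengthenings of nodes of positions in $\bigcup_nJ_n$. It is a tree by construction, and $\cT^*\subseteq\cT_0$. Let $\cT\subseteq\cT^*$ be a tree and $n<\omega$. Every node of $\cT$ has an extension in $\cT$ with a longer stem. So some $u\in\cT$ comes from a position in $J_m$ with $m>n$. Let $(n+1,u',\cT')$ be the ancestor of that position in $J_{n+1}$, possibly the position itself. All nodes of $\cT^*$ below $u$ come from this ancestor or its descendants, so $\cT\res u\subseteq\cT'$. Finally, $(\cT',c)\in E_n$ for some $c\subseteq f(\alpha)$.
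\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
We first choose $\alpha$, $\vec E$, a node $(s_0,q_0)\in\cT_0$ and a countable set $Z\in V$ of parameters.

In case $(i)$, fix for each nonzero $\beta<\omega_1$ an enumeration $\vec E^\beta$ of $\{E^i\mid i<\beta\}$ of length $\omega$. For each position that is lost in the game for $(\beta,\vec E^\beta)$, fix a request witnessing that it is $\xi$-lost for the least possible $\xi$. Given $n,s,\cT$, there are fewer than $\gamma$ many pairs $(\beta,q)$ with $q\in B_s$. So there is $\rho(n,s,\cT)<\gamma$ that bounds the first coordinates of all requests fixed for positions of the form $(n,(s,q),\cT)$, for all $\beta$. Put
$$w=(\rho,\langle E^i\mid i<\omega_1\rangle,\cR,\PP_\gamma,V_{\gamma+\omega}).$$
As the forcings $B_s$ preserve $f$, there are $(s_0,q_0)\in\cT_0$ and $\alpha\in S_b$ such that $q_0$ forces the existence of a slim $X\prec H_\theta$ with $\delta^X=\alpha$ that contains $w,s_0,\cT_0$ and the generic filter. Let $\vec E=\vec E^\alpha$ and $Z=\{w\}\cup\{E^i\mid i<\alpha\}$.

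In case $(ii)$, let $\alpha=\delta^{X_*}$ and $Z=X_*$, and let $\vec E$ enumerate the dense sets in $X_*$.

Call a position $(n,(s,q),\cT)$ \emph{guarded} if $q$ forces that there is a slim $X\prec H_\theta^{V[\dot H]}$ with $\delta^X=\alpha$ and $Z\cup\{s,\cT,\dot H\}\subseteq X$. Here $\dot H$ names the $B_s$-generic filter. In both cases $(0,(s_0,q_0),\cT_0)$ is guarded, and strengthenings of guarded positions are guarded. So by Lemma \ref{fusion} it suffices to show that no guarded position is lost.

Suppose otherwise. Let $t=(n,(s,q),\cT)$ be guarded and $\xi$-lost, with $\xi$ as small as possible. Let $(\nu,L)$ be a witnessing request, in case $(i)$ the one fixed above. Take a generic $H\ni q$ and a model $X\in V[H]$ as in the definition of guarded.

We may assume that $X$ contains some $\nu'\in[\nu,\gamma)$. In case $(i)$ take $\nu'=\rho(n,s,\cT)$. In case $(ii)$, $\gamma$ is measurable in $V[H]$, and we replace $X$ by $X(\nu')$ for a large $\nu'$ as in (\ref{endext}). This adds neither countable ordinals nor subsets of $\CC$ to $X$.

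In $V[H]$, let $\cA$ be the set of triples $(B_{s'}/H,q',c)$ such that
\begin{itemize}
\item $s'$ properly extends $s$, and its first new entry answers $(\nu',L)$ over $p_s$,
\item $q'\in B_{s'}/H$ and
\item there is $\cT'\subseteq\cT$ with $(s',q')\in\cT'$ and $(\cT',c)\in E_n$.
\end{itemize}
All parameters of this definition are in $X$, so $\cA\in X$.

\begin{claim}
In $V[H]$, $\cA$ satisfies the assumption of Lemma \ref{catch}.
\end{claim}
\begin{proof}
The quotients $B_{s'}/H$ preserve $f$ because the $B_{s'}$ do. Let $e=\dot e^H$ be a stationary set of slim subsets of $V_{\nu_1}^{V[H]}$, where $\nu_1<\gamma$. By Lemma \ref{root}, $e$ has a root, say of length $L_1$. Let $q_1\leq q$ in $H$ force this.

Work in $V$ and let $q_2\leq q_1$ be arbitrary. Some $(s_1,r)\in\cT$ answers $(\max(\nu',\nu_1),\max(L,L_1))$ over $(s,q_2)$. Strengthening $r$, we may assume it forces that $\dot e$ is anchored at a specific $c_0$. Since $E_n$ is dense, there is $(\cT',c)\in E_n$ with $\cT'\subseteq\cT\res(s_1,r)$ and $c\supseteq c_0$. Take any $(s',q')\in\cT'$. Then $q'$ forces that $\dot e$ is anchored at $c$, and the projection $\pi(q')$ to $B_s$ is below $q_2$.

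By genericity, we can find such $s',q',c$ with $\pi(q')\in H$. The triple $(B_{s'}/H,q',c)$ is as required.
\end{proof}

As $\gamma$ is Woodin in $V[H]$, Lemma \ref{catch} yields $a=(Q,q',c)\in\cA$ with $c\subseteq f(\alpha)$ and $X\sqsubseteq X(a)$, and an $(X(a),f)$-semigeneric $q''\leq q'$. By elementarity, $X(a)$ contains witnesses $s',\cT'$ to $a\in\cA$. Let $H'\ni q''$ be $Q$-generic over $V[H]$. Then $H'$ is $B_{s'}$-generic over $V$ and induces $H$. The model $X(a)[H']$ is slim, meets $\omega_1$ in $\alpha$ and includes $Z\cup\{s',\cT',H'\}$.

Choose $r\leq q'$ in $H'$ that forces the existence of such a model and satisfies $(s',r)\leq(s,q)$. Then $(n+1,(s',r),\cT')$ is a guarded response to $(\nu,L)$ at $t$. It has a strengthening that is $\xi'$-lost for some $\xi'<\xi$. That strengthening is guarded, contradicting the choice of $\xi$.
\end{proof}

\begin{thm}\label{treeingamma}
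$\NN_\gamma$ preserves $f$. In setting \textup{(b)}, if $\gamma$ is also measurable, then $\NN_\gamma$ is faithful.
\end{thm}
\begin{proof}
Let $\cR=\NN_\gamma$. A name $\dot D$ for a dense subset of $\CC$ gives the dense set $E=\{(\cT,c)\mid\cT\forces c\in\dot D\}$. A tree that catches $E$ at $\alpha$ forces that $f(\alpha)$ meets $\dot D$. So the first assertion follows from Theorem \ref{limit}$(i)$ and Fact \ref{criterion}.

For the second, let $\cT_0$, $a$ and $\eta$ be given, and pick $(s,q)\in\cT_0$. As $B_s$ is faithful, there are $X\in e(a,\eta)$ containing the relevant parameters and an $(X,f)$-semigeneric $q_0\leq q$. The tree given by Theorem \ref{limit}$(ii)$ is $(X,f)$-semigeneric.
\end{proof}

\section{Forcing ``$\NS$ is $\omega_1$-dense'' and $\QM$}\label{finalsection}

\subsection{Two rounds of reflection}

\begin{lemm}\label{first}
Let $\gamma$ be inaccessible. In setting \textup{(a)}, assume that the Woodin cardinals are stationary in $\gamma$. In setting \textup{(b)}, assume that $\gamma$ carries a normal measure $U$ concentrating on measurable Woodin cardinals. Then $\PP_\gamma\in\Gamma$.
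\end{lemm}
\begin{proof}
Let $W$ be the set of Woodin cardinals $\beta<\gamma$ with $\NN_\beta\in\Gamma$. By Theorem \ref{treeingamma}, $W$ is stationary, and in setting (b) $W\in U$.

Fix $p\in\PP_\gamma$. For a $\PP_\gamma$-name $\dot D$ for a dense subset of $\CC$, let $E(\dot D)=\{(p',c)\mid p'\forces c\in\dot D\}$. For club many $\beta<\gamma$, $E(\dot D)\cap V_\beta$ is dense in $(\PP_\gamma\cap V_\beta)\times\CC$. We then say that $\beta$ \emph{reflects} $\dot D$.

Let $\beta\in W$ with $p\in V_\beta$, and form nodes and trees at $\beta$. Put
$$\cR=\{\cU\res u\mid u\in\cU\},\qquad\cT_0=\cU\res(\langle p\rangle,1),$$
$$E_\beta(\dot D)=\{(\cU\res u,c)\mid([u],c)\in E(\dot D)\}.$$
If $\beta$ reflects $\dot D$, then $E_\beta(\dot D)$ is dense in $\cR\times\CC$. Indeed, for $u=(s,q)$ and $p'\leq[u]$ in $\PP_\beta$, the pair $(s^\frown\langle p'\rangle,1)$ is a node below $u$.

Suppose $\cT^*\subseteq\cT_0$ is a tree. Apply Lemma \ref{codes}$(i)$ to $\NN_\beta\res\cT^*$ and the set $A\subseteq\beta$ of Lemma \ref{branch}. This gives $p^*\leq p$ in $\PP_\gamma$ with the following property:
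\begin{equation}\label{transfer}
\text{if }\cT^*\text{ catches }E_\beta(\dot D)\text{ at }\alpha\text{, then }p^*\forces\text{``}f(\alpha)\text{ meets }\dot D\text{''}.
\end{equation}
To see this, let $G\ni p^*$ be generic. Then $A_G\cap\beta$ is the set $A$ of an $\NN_\beta$-generic filter containing $\cT^*$. So $A_G$ realizes some $[u]$ with $([u],c)\in E(\dot D)$ and $c\subseteq f(\alpha)$. By Lemma \ref{codes}$(iii)$, $[u]\in G$.

Given $b$ and $\langle\dot D_i\mid i<\omega_1\rangle$, choose $\beta\in W$ with $p\in V_\beta$ that reflects every $\dot D_i$. Theorem \ref{limit}$(i)$, (\ref{transfer}) and Fact \ref{criterion} show that $\PP_\gamma$ preserves $f$.

In setting (b), let also $a$ and $\eta$ be given. Since $B_p$ is faithful, there are $X\in e(a,\eta)$ containing $p,\PP_\gamma,U,W$ and an $(X,f)$-semigeneric $q\in B_p$. Take $\beta\in\bigcap(U\cap X)$. Then $\beta\in W$ is measurable, $p\in V_\beta$, and $\beta$ reflects every $\dot D\in X$. By (\ref{endext}), $X\sqsubseteq X(\beta)$ and $q$ is $(X(\beta),f)$-semigeneric. Moreover $E_\beta(\dot D)\in X(\beta)$ for all $\dot D\in X$. Apply Theorem \ref{limit}$(ii)$ to $X(\beta)$ and the node $(\langle p\rangle,q)$. By (\ref{transfer}), the resulting $p^*$ is $(X,f)$-semigeneric.
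\end{proof}

\begin{lemm}\label{second}
Suppose $\kappa$ is inaccessible and $\PP_\gamma\in\Gamma$ for stationarily many inaccessible $\gamma<\kappa$. Then $\PP_\kappa$ preserves $f$ and forces that every stationary subset of $\omega_1$ contains some $S_c$ modulo $\NS$. In particular, it forces that $\NS$ is $\omega_1$-dense.
\end{lemm}
\begin{proof}
Let $G$ be $\PP_\kappa$-generic and write $H_p=A_G\cap B_p$ for $p\in G$.

\begin{claim}
Every subset of $\omega_1^V$ in $V[G]$ belongs to $V[H_p]$ for some $p\in G$.
\end{claim}
\begin{proof}
Let $\dot T$ name such a set and let $p\in\PP_\kappa$. Let $D_i$ be the set of conditions that decide ``$i\in\dot T$''. Choose $\gamma<\kappa$ such that $p\in\PP_\gamma\in\Gamma$ and $D_i\cap V_\gamma$ is dense in $\PP_\gamma$ for all $i<\omega_1$. Apply Lemma \ref{codes}$(i)$ to $\PP_\gamma\res p$ and its generic subset of $\gamma$, to get $p^*\leq p$.

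If $p^*\in G$, then $A_G\cap\gamma$ realizes a member of each $D_i\cap V_\gamma$. Every condition in $\PP_\gamma$ that it realizes is in $G$. So $\dot T^G$ can be computed from $A_G\cap\gamma\in V[H_{p^*}]$. The claim follows by density.
\end{proof}

Each $B_p$ preserves $f$, so by the claim and Fact \ref{criterion} so does $\PP_\kappa$. In particular all $S_c$ are stationary in $V[G]$.

Let $T\subseteq\omega_1$ be in $V[H_p]$, and let $\nu=\omega_1+1$. Any $p_1\leq p$ can be restricted so that $B_{p_1}$ forces either that $e_T$ is nonstationary, or that it has a root of a specific length $L$. In the first case put $L=0$. By Lemma \ref{codes}$(i)$ we can then extend $p_1$ to a code for $B_{p_1}\ast\Anc(\nu,L)$. By Lemma \ref{anchor}, in that extension $T$ is nonstationary or contains some $S_c$ modulo $\NS$. By density, this is true in $V[G]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
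Call the ground model $V_0$ and let $V=V_0[f]$ be its extension by $\FF$. The large cardinal assumptions below persist to $V$.

$(i)$ Let $\kappa$ be weakly compact and Woodin. By $\Pi^1_1$-reflection, the Woodin cardinals are stationary in $\kappa$. By $\Pi^1_1$-reflection again, they are stationary in stationarily many inaccessible $\gamma<\kappa$. In setting (a), Lemmas \ref{first} and \ref{second} show that $\PP_\kappa$ preserves $f$ and forces that $\NS$ is $\omega_1$-dense.

Let $p_0$ be a code for $\Anc(\omega_1+1,0)$. If $S\subseteq\omega_1$ is stationary in $V_0$, then $\emptyset$ is a root of $e_S$ in $V$, by Lemma \ref{faithful}$(i)$. So $p_0$ forces that $S$ contains some $S_c$ modulo $\NS$, and hence that $S$ is stationary. Thus $\FF\ast(\PP_\kappa\res p_0)$ is as required.

$(ii)$ Let $\kappa$ be Woodin of Mitchell order at least $3$. Every normal measure on a Woodin cardinal concentrates on Woodin cardinals. So $\kappa$ itself and stationarily many $\gamma<\kappa$ carry a normal measure concentrating on measurable Woodin cardinals. In setting (b), $\PP_\kappa$ is faithful by Lemma \ref{first}, and it forces that $\NS$ is $\omega_1$-dense by Lemmas \ref{first} and \ref{second}. By Lemma \ref{faithful}$(iii)$, $\FF\ast\PP_\kappa$ is semiproper.
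\end{proof}

\subsection{Consistency of $\QM$ from one supercompact cardinal}

\begin{proof}[Proof of Theorem \ref{mainqm}]
Let $\kappa$ be supercompact in $V_0$, and work in $V=V_0[f]$ in setting (b). As $\kappa$ is Woodin of Mitchell order at least $3$, the forcing $\PP=\PP_\kappa$ is in $\Gamma$ and $\FF\ast\PP$ is semiproper. We show that $\PP$ forces that $f$ witnesses $\QM$. This is immediate from the next two claims.

\begin{claim}\label{fa}
If $\PP\ast\dot Q\in\Gamma$, then $\PP$ forces that for every $r\in\dot Q$ and any $\omega_1$ many dense subsets of $\dot Q$, some filter contains $r$ and meets them all.
\end{claim}
\begin{proof}
Suppose $p\in\PP$ forces that $\dot r$ and $\langle\dot D_i\mid i<\omega_1\rangle$ form a counterexample. We may assume that $\dot Q$ is a forcing on an ordinal. Take a $\lambda$-supercompactness embedding of $V_0$ with critical point $\kappa$, for $\lambda$ large, and lift it to $j\colon V\to M$.

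Membership in $\Gamma$ can be checked at a single $\theta$. So $M$ computes $\PP$ correctly and sees that $\PP\ast\dot Q\in\Gamma$. By Lemma \ref{codes}$(i)$ in $M$, there is a code $p^*\leq p$ in $j(\PP)$ for $(\PP\ast\dot Q)\res(p,\dot r)$, whose set agrees below $\kappa$ with the set added by $\PP$.

Let $G^*\ni p^*$ be $j(\PP)$-generic over $V$. Then $M[G^*]$ contains a $\PP\ast\dot Q$-generic filter $G\ast K\ni(p,\dot r)$ with $A_{G^*}\cap\kappa=A_G$. It is generic over $V$ by the closure of $M$. Each $p'\in G$ is realized by $A_{G^*}$, so $j(p')=p'\in G^*$ by Lemma \ref{codes}$(iii)$. Hence $j$ lifts to $j\colon V[G]\to M[G^*]$.

As $j\res\lambda\in M$, we have $j[K]\in M[G^*]$. This set generates a filter that contains $j(\dot r^G)$ and meets $j(\dot D_i^G)$ for all $i<\omega_1$. By elementarity, $V[G]$ has a filter of the kind that $p$ ruled out.
\end{proof}

\begin{claim}
If $\PP$ forces that $\dot Q$ preserves $f$, then $\PP\ast\dot Q\in\Gamma$.
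\end{claim}
\begin{proof}
We have to check faithfulness. Let $(p,\dot r)$, $a\subseteq[H_\theta^{V_0}]^\omega$ and $\eta$ be given, and let $G\ast K\ni(p,\dot r)$ be generic. Take $\nu>\theta$. In $V[G]$, let $e$ be the set of slim $y\subseteq V_\nu$ such that $f(\delta^y)(0)>\eta$ and $X_0\sqsubseteq y$ for some $X_0\in a$. The faithfulness of $\PP$, applied to a lift of $a$, shows that $e$ is stationary. Let $c$ be a root of $e$, of length $L+1$ say.

Since $\PP\ast\Anc(\nu,L)\in\Gamma$, we can apply Claim \ref{fa} to $\Anc(\nu,L)$ and the condition $(\{(c,e)\},\emptyset)$. We get in $V[G]$ a continuous increasing sequence $\langle y_i\mid i<\omega_1\rangle$ of countable sets such that $\omega_1\subseteq\bigcup_iy_i$, and $y_i\in e$ whenever $c\subseteq f(\delta^{y_i})$.

In $V[G][K]$, $f$ is still a witness. So there is a slim $Y\prec H_{\theta'}$, for $\theta'$ large, that contains $G$, $K$ and this sequence, with $c\subseteq f(\delta^Y)$. Then $y_{\delta^Y}\sqsubseteq Y$, so $y_{\delta^Y}\in e$, and there is $X_0\in a$ with $X_0\sqsubseteq Y$. Put $X=X_0[f]$. We have $X\in e(a,\eta)$ and $X[G\ast K]\subseteq Y$. So some condition in $G\ast K$ below $(p,\dot r)$ is $(X,f)$-semigeneric.
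\end{proof}

This completes the proof of Theorem \ref{mainqm}.
\end{proof}

\section{A Lower Bound}\label{lowersection}

\emph{Divergent models of $\AD^+$} are models $L(A,\RR)$ and $L(B,\RR)$ of $\AD^+$ with $A,B\subseteq\RR$, $A\notin L(B,\RR)$ and $B\notin L(A,\RR)$. They were introduced by Woodin, who proved their existence consistent relative to a Woodin limit of Woodin cardinals, see \cite{farah}. We quote three results.

\begin{fact}[Woodin, see \cite{steeldm} and {\cite[Section 1]{st}}]\label{ub}
Suppose there is a proper class of Woodin cardinals and $A\subseteq\RR$ is universally Baire. Then $L(A,\RR)\models\AD^+$. For set generic $G$, the canonical extension $A_G$ is universally Baire in $V[G]$, and $L(A,\RR)$ embeds elementarily into $L(A_G,\RR^{V[G]})$.
\end{fact}

\begin{fact}[Sargsyan, {\cite[Theorem 6.26]{sargsyan}}]\label{sarg}
If there are divergent models of $\AD^+$, then there is an inner model of $\AD_{\RR}+$``$\Theta$ is regular'' that contains all reals.
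\end{fact}

\begin{fact}[see {\cite[Fact 2.4]{astwz}}]\label{dense}
If $I$ is a normal $\omega_1$-dense ideal on $\omega_1$, then $\mathcal P(\omega_1)/I$ is forcing equivalent to $\mathrm{Col}(\omega,\omega_1)$. Its generic ultrapowers are wellfounded and closed under $\omega$-sequences in the extension.
\end{fact}

\begin{proof}[Proof of Theorem \ref{lower}]
By Fact \ref{ub}, members of $\mathcal O$ stay in $\mathcal O$ after set forcing. So the assumptions hold in the extension with the dense ideal $I$, which we now call $V$. Fix an injection $h\colon\omega_1\to\mathcal O$. Let $U$ be generic for $\mathcal P(\omega_1)/I$, let $j\colon V\to N$ be the generic ultrapower, and put $x=j(h)(\omega_1^V)$.

We have $x\notin V$. Otherwise $j(x)=x$, so $\{\alpha\mid h(\alpha)=x\}\in U$, which is impossible as $h$ is injective.

Work in $V[U]$, which has the same reals as $N$. By elementarity there is $A\subseteq\RR$ such that $L(A,\RR)\models\AD^+$ and $x$ is ordinal definable in $L(A,\RR)$. Let $\xi$ be the Wadge rank of $A$ in $L(A,\RR)$. Assume that there are no divergent models.

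Suppose $L(B,\RR)\models\AD^+$ and $B$ has Wadge rank $\xi$ there. One of the two models contains both $A$ and $B$. Wadge ranks are absolute between these models, as they have the same reals. So by Wadge's lemma, $B$ is Wadge equivalent to $A$ or to its complement, and $L(B,\RR)=L(A,\RR)$.

Thus $L(A,\RR)$ is definable from $\xi$, and $x$ is ordinal definable in $V[U]$. By the homogeneity of $\mathrm{Col}(\omega,\omega_1)$, we get $x\in V$, a contradiction. So $V[U]$ has divergent models, and Fact \ref{sarg} finishes the proof.
\end{proof}

\begin{rem}
In the least mouse with a proper class of Woodin cardinals, the countable initial segments have universally Baire iteration strategies, so that every real is in $\mathcal O$; compare \cite{steelmice} and \cite{farah}. That mouse is too small to have a generic extension with an inner model of $\AD_{\RR}+$``$\Theta$ is regular''. Granting these facts of inner model theory, which we do not reprove, Theorem \ref{lower} shows that even a proper class of Woodin cardinals does not suffice to force ``$\NS$ is $\omega_1$-dense'' while preserving $\omega_1$.
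\end{rem}

The assumption used for Theorem \ref{main}$(i)$ is stronger than a Woodin limit of Woodin cardinals, so a gap remains.

\begin{que}
If there is a Woodin limit of Woodin cardinals, must there be an $\omega_1$-preserving forcing that makes $\NS$ $\omega_1$-dense?
\end{que}

\end{document}
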